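\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\VV}{\mathbf V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
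\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\gr}{\operatorname{gr}}

\title{Closures of planes in convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Ratner--Shah theorem for strictly convex real projective manifolds, in every dimension and codimension. In a closed, or more generally strongly convex cocompact, manifold, the closure of a complete totally geodesic plane of dimension at least two in the convex core is a closed immersed submanifold. It is totally geodesic unless it is the secant variety attached to a complex, quaternionic or octonionic hyperbolic lattice, and this exception does occur. Every closed invariant family of planes is carried by finitely many such submanifolds. No pinching condition is assumed.
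\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a closed real hyperbolic manifold, a geodesic can have a fractal closure, but the closure of a geodesic plane of dimension at least two is always a closed immersed totally geodesic submanifold. This is a theorem of Ratner \cite{rat} and Shah \cite{shah}. McMullen--Mohammadi--Oh \cite{mmo} and Lee--Oh \cite{lo} extended it to certain convex cocompact hyperbolic manifolds. All these proofs use unipotent flows on a homogeneous space.

In higher rank, the role of convex cocompact groups is played by Anosov subgroups. In their locally symmetric spaces this rigidity breaks down: Dey--Oh \cite{do} found geodesic planes with fractal closure. On the other hand, Danciger--Gu\'eritaud--Kassel \cite{dgk} showed that a projective Anosov group preserving a properly convex open set is the holonomy of a convex cocompact \emph{projective} manifold. This class contains the closed strictly convex manifolds of Benoist \cite{ben}. It is natural to ask whether these manifolds, which look much more like hyperbolic ones, have the rigidity of Ratner and Shah.

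They have many planes: in a closed convex projective manifold, every tangent subspace is tangent to a complete totally geodesic submanifold. But there is no homogeneous space behind them. The automorphism group of the universal cover is usually discrete, its boundary is usually not $C^2$, and the action on this boundary can be arbitrarily far from conformal. To our knowledge, the closest result in this setting is due to Dey--Douba--Tsouvalas \cite{ddt}. They obtain a dense orbit of hyperplanes for closed manifolds whose holonomy contains a Zariski-dense subgroup of the stabilizer of an ellipsoid.

In this paper we determine the closures of all planes in the convex core. The answer is the classical one, with a single new family of exceptions.

\subsection{Planes and standard spheres}

Throughout the paper, $V$ is a finite-dimensional real vector space and $\Omega\subset\PP(V)$ is a properly convex open set, strictly convex with $C^1$ boundary. We write $\eta^*$ for the hyperplane tangent to $\partial\Omega$ at $\eta$. We fix an infinite discrete group $\Gamma\subset\PGL(V)$ preserving $\Omega$, with limit set $\Lambda\subset\partial\Omega$. We assume that $\Gamma$ acts cocompactly on the \emph{convex core}, which is the convex hull of $\Lambda$ in $\Omega$. In the terminology of \cite{dgk}, the action is \emph{strongly convex cocompact}. We set $M=\Gamma\backslash\Omega$, and speak of manifolds even if $\Gamma$ has torsion.

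A \emph{plane} is a nonempty intersection $P=\Omega\cap\PP(W)$ of dimension at least two. A \emph{chord} of a subset $\Sigma\subset\partial\Omega$ is a line of $\Omega$ with both endpoints in $\Sigma$.

The exceptions come from the following model. Let $\KK$ be the complex numbers, the quaternions or the octonions, and let $m\geq2$, with $m=2$ for the octonions. Let $W_\KK$ be the real vector space of trace-zero matrices of size $m+1$ over $\KK$ which are self-adjoint for a Hermitian form of signature $(m,1)$. The isometry group of the hyperbolic space $\mathbb H^m_\KK$ acts on $W_\KK$ and preserves the trace form $B$. The matrices of rank one form a closed orbit $Y\subset\PP(W_\KK)$, a copy of $\partial\mathbb H^m_\KK$. On a connected cone lifting $Y$, we have $B(y,y')>0$ unless $y$ and $y'$ are proportional.

\begin{definition}
\begin{itemize}
\item A \emph{linear sphere} is the boundary of a plane contained in the convex core. A \emph{circle} is a linear sphere of dimension one.
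\item A \emph{Hermitian sphere} is a subset $\varphi(Y)$ of $\Lambda$, where $\varphi:W_\KK\to V$ is linear and injective, and $\varphi^{-1}(\varphi(y)^*)=y^\perp$ for all $y\in Y$.
\item A \emph{standard sphere} is a sphere of one of these two kinds. Its \emph{type} is its dimension in the first case, and $(\KK,m)$ in the second. It is \emph{periodic} if its stabilizer in $\Gamma$ acts cocompactly on the union of its chords.
\end{itemize}
\end{definition}

A circle is thus a convex plane curve, in general only $C^1$. The chords of a linear sphere fill a plane. Those of a Hermitian sphere fill a single orbit of the isometry group of $\mathbb H^m_\KK$. This orbit has dimension $(2m-1)\dim_\RR\KK$ and is not a plane. In both cases, the chords of a periodic sphere project to a closed immersed submanifold of $M$.

\subsection{Closures of planes}

Here is our main result.

\begin{theorem}\label{thm:closure}
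Let $P$ be a plane contained in the convex core. There is a periodic standard sphere $\Sigma\supset\partial P$ with the following property: the closure of the $\Gamma$-orbit of the set of lines of $P$ is the $\Gamma$-orbit of the set of chords of $\Sigma$. In particular, the closure of the image of $P$ in $M$ is a closed immersed submanifold, and either
\begin{enumerate}
\item it is totally geodesic, or
\item it is the image of the union of the chords of a Hermitian sphere, on which a subgroup of $\Gamma$ acts as a uniform lattice of $\mathrm{Isom}(\mathbb H^m_\KK)$.
\end{enumerate}
\end{theorem}

If $M$ is closed, the theorem applies to every plane. The second case cannot be omitted in general: Example~\ref{ex:chain} gives a plane whose closure is a cubic hypersurface in a convex cocompact $7$-manifold. It can often be excluded for reasons of dimension.

\begin{corollary}\label{cor:dimension}
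If $\dim M\leq6$ or $\dim P\geq9$, then the closure of the image of $P$ is a closed immersed totally geodesic submanifold of $M$.
\end{corollary}

\subsection{Closed invariant families of planes}

We deduce Theorem~\ref{thm:closure} from a finiteness statement. Circles are topologized as a subset of the space of two-dimensional planes of $\Omega$.

\begin{theorem}\label{thm:families}
Let $\cX$ be a closed $\Gamma$-invariant set of circles. There are finitely many periodic standard spheres $\Sigma_1,\dots,\Sigma_r$ such that
\begin{enumerate}
\item every circle of $\cX$ is contained in a $\Gamma$-translate of some $\Sigma_i$;
\item any two points of $\Sigma_i$ lie on a circle of $\cX$ contained in $\Sigma_i$.
\end{enumerate}
\end{theorem}

Taking for $\cX$ the set of all circles, we see that the planes of the convex core fill a finite union of closed submanifolds of $M$. Here is another consequence.

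\begin{corollary}\label{cor:dense}
Suppose that $M$ is closed and that $\partial\Omega$ contains no Hermitian sphere, as is the case if $\dim M\leq6$. Then any infinite family of maximal proper closed totally geodesic submanifolds of dimension at least two has dense union.
\end{corollary}

\subsection{Expanding random walks}

In place of a unipotent flow we use a reversible random walk along the plane. It separates nearby planes exponentially fast. Theorem~\ref{thm:drift}, which is independent of convex geometry, says that a closed invariant set carrying a nonatomic stationary measure for such a walk contains a rational curve.

A curve of planes sweeps out a larger subset of $\Lambda$. In general this subset is cut out by a nonlinear variety. We therefore repeat the argument with varieties in place of planes, until we reach a periodic one.

\begin{remarks}
\begin{enumerate}[label=(\alph*)]
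\item The proof of Theorem~\ref{thm:drift} is an exponential drift argument, a method introduced by Benoist--Quint \cite{bq}. The configuration of four points and the use of bounded subspaces come from Eskin--Mirzakhani \cite{em}. They were carried over to smooth dynamics by Brown--Rodriguez Hertz \cite{br} and Brown--Eskin--Filip--Rodriguez Hertz \cite{befr}. Our walks have place-dependent transitions and preserve no volume, so we give a full proof. It is short because the maps are linear and we only need a conclusion about closed sets.
\item To keep the walk away from periodic spheres we use Margulis functions, following Eskin--Margulis \cite{ema} and Eskin--Mirzakhani--Mohammadi \cite{emm}.
\item For closed Riemannian manifolds of negative curvature, a statement similar to Theorem~\ref{thm:closure} is conjectured by Filip--Fisher--Lowe \cite{ffl}.
\end{enumerate}
\end{remarks}

\subsection{Organization of the paper}

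Section~\ref{sec:reminders} collects background material. Section~\ref{sec:drift} proves the theorem on random walks, and Section~\ref{sec:walks} constructs the walks to which we apply it. Section~\ref{sec:families} carries out the induction on varieties. The results above are proved in Section~\ref{sec:proofs}, which ends with an example. Appendix~\ref{app} lists some questions.

\section{Reminders and basic facts}\label{sec:reminders}

The letters $c,C$ denote positive constants which may change from line to line. Vector spaces carry Euclidean norms and projective spaces carry the angular metric. Polynomials are evaluated on unit vectors.

\subsection{Dynamics on the limit set}\label{subsec:dynamics}

We lift $\Gamma$ to $\mathrm{SL}^\pm(V)$. By \cite[Th.\,1.15]{dgk}, the group $\Gamma$ is word hyperbolic and projective Anosov, and $\Gamma\cup\Lambda$ is its Gromov compactification. Let $|\gamma|$ be the word length of $\gamma$, and $\sigma_1(\gamma)\geq\sigma_2(\gamma)$ its first two singular values.

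\begin{fact}[{see \cite{bps} and \cite[\S\,8]{dgk}}]\label{fact:anosov}
We have $(\sigma_1/\sigma_2)(\gamma)\geq ce^{c|\gamma|}$. If $\gamma_n\to\eta$ and $\gamma_n^{-1}\to\xi$, then all accumulation points of $\gamma_n/\|\gamma_n\|$ have image $\eta$ and kernel $\xi^*$. Thus $\gamma_n\to\eta$ locally uniformly off $\xi^*$, and $\gamma_n^{-1}\to\xi$ locally uniformly off $\eta^*$.
\end{fact}

Applying $\gamma_n^{-1}$ therefore amounts to zooming in at $\eta$. Recall that $\eta^*\cap\overline\Omega=\{\eta\}$.

By cocompactness and hyperbolicity, we can fix $r_0>0$ with the following two properties. First, a standard sphere is periodic if and only if finitely many of its translates have diameter $\geq r_0$. In that case the same holds for any positive bound on the diameter. Second, if $\eta,\eta'\in\Lambda$ are at distance $\geq r$, and $\gamma$ lies on a geodesic ray from the identity to $\eta$ with $|\gamma|$ large in terms of $r$, then $\gamma^{-1}\eta$ and $\gamma^{-1}\eta'$ are at distance $\geq r_0$.

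\subsection{Limits of varieties}

Our varieties are projective and defined over $\RR$. Let $\cP_D$ be the space of real homogeneous polynomials of degree $D$ on $V$, and $I_D(\cK)$ the subspace of those vanishing on $\cK$. We use three classical facts.
\begin{itemize}
\item A sequence of irreducible varieties of dimension $k$ and degree $\leq D$ has a subsequence whose complex points converge to a variety of pure dimension $k$ and degree $\leq D$.
\item An irreducible variety $\cK$ of degree $\leq D$ is the zero set of $I_D(\cK)$. At a smooth point, the differentials of these polynomials span the conormal space \cite{mum}.
\item The ideal of the highest weight orbit in an irreducible representation of a semisimple group is generated by quadrics (Kostant, see \cite[Ch.\,10]{pro}).
\end{itemize}

\begin{lemma}\label{lem:persist}
Let $\cK_n,\cK$ be irreducible varieties of dimension $k$ and degree $\leq D$, with $I_D(\cK_n)\to I_D(\cK)$. Near a smooth real point of $\cK$, write $\cK$ as the transverse intersection of hypersurfaces $f^j=0$, with $f^j\in I_D(\cK)$. If $f^j_n\in I_D(\cK_n)$ tends to $f^j$, then for large $n$ the equations $f_n^j=0$ define $\cK_n$ on a fixed neighborhood of this point.
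\end{lemma}

\begin{proof}
Any limit of the $\cK_n$ is a $k$-dimensional subvariety of $\cK$, hence equals $\cK$. In a small complex ball, the equations $f^j_n=0$ define a connected $k$-manifold. It contains the part of $\cK_n$ in this ball, which is nonempty and of pure dimension $k$. So the two coincide.
\end{proof}

\subsection{Standard spheres}

\begin{lemma}\label{lem:standard}
\begin{enumerate}
\item The standard spheres of a given type and of diameter $\geq r>0$ form a compact set.
\item If a nonempty open subset of a standard sphere $\Sigma$ lies in a standard sphere $\Sigma'$, then $\Sigma\subset\Sigma'$. If moreover $\Sigma$ is linear and $\Sigma'$ is Hermitian, then $\Sigma$ is an ellipsoid.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear for linear spheres. Consider Hermitian spheres $\varphi_n(Y)$, with $\|\varphi_n\|=1$. Each one contains three points at mutual distance $\geq r/4$. The isometry group of $\mathbb H^m_\KK$ is cocompact on triples of $Y$, so we may assume that they are the images of three uniformly separated points of $Y$, which we call marked.

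Let $\alpha_n(y)$ be a unit form defining $\varphi_n(y)^*$. Then $\alpha_n(y)\circ\varphi_n=\pm t_n(y)B(y,\cdot)$ with $t_n(y)>0$. Hence
\[t_n(y)B(y,y')\leq|\varphi_n(y')|,\]
and the two sides are comparable whenever the images of $y,y'$ are at distance $\geq r/8$.

Since $Y$ spans $W_\KK$, some $y'$ has $|\varphi_n(y')|\geq c$. Its image is at distance $\geq r/8$ from the images of two marked points, so $t_n\geq c$ at these two points. The inequality then gives $|\varphi_n|\geq c$ on all of $Y$. In turn, $t_n\geq c$ on all of $Y$. So for any limit $\varphi$ of the $\varphi_n$, each form $B(y,\cdot)$ is the pullback of a form defining $\varphi(y)^*$. These forms span $W_\KK^*$. Therefore $\varphi$ is injective and defines a Hermitian sphere.

(2) The sphere $\Sigma'$ is the intersection of $\partial\Omega$ with a variety. If $\Sigma$ is Hermitian, we conclude by analytic continuation. If both spheres are linear, we use that an open subset of $\Sigma$ has the same span as $\Sigma$.

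Suppose that $\Sigma=\partial\Omega\cap\PP(W)$ and that $\Sigma'$ is Hermitian. Two independent quadrics on $W$ cannot both vanish on a piece of a strictly convex hypersurface. So $\Sigma'\cap\PP(W)$ is a quadric hypersurface. It is contained in $\Sigma$, hence is an ellipsoid equal to $\Sigma$.
\end{proof}

\section{Expanding random walks in projective space}\label{sec:drift}

In this section only, $\Gamma$ may be any group acting linearly on a finite-dimensional real vector space $\VV$. We write $d$ for the metric of $\PP(\VV)$.

\subsection{Statements}

Let $Z\subset\PP(\VV)$ be closed and $\Gamma$-invariant. Let $a:\PP(\VV)\to[0,1]$ be Lipschitz, and set $X=Z\cap\operatorname{supp}a$ and $X_+=Z\cap\{a>0\}$. Let $S\subset\Gamma$ be a finite symmetric set containing the identity, such that $\max_{s\in S}a(sx)=1$ for all $x\in X$. The associated \emph{walk} on $X$ moves from $x$ to $sx$ with probability
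\[p(x,s)=a(sx)\Big/\sum_{s'\in S}a(s'x).\]
We denote its positions by $x_n$, its steps by $s_n$, and we set $g_n=s_{n-1}\cdots s_0$.

\begin{definition}\label{def:expanding}
The walk is \emph{expanding} if there are $n_0\geq1$ and $\varepsilon,\theta,\delta_0\in(0,1)$ such that, for all $x\in X$ and $x'\in Z$ with $0<d(x,x')\leq\delta_0$,
\[\EE_x\,d(g_{n_0}x,g_{n_0}x')^{-\varepsilon}\leq\theta\,d(x,x')^{-\varepsilon}.\]
\end{definition}

By a \emph{rational curve} we mean a nonconstant map $\RR\to\PP(\VV)$ given by polynomials.

\begin{theorem}\label{thm:drift}
Let $\nu$ be an ergodic stationary probability measure for an expanding walk. Either $\nu$ has finite support, or $\nu$-almost every point lies on a rational curve contained in $Z$.
\end{theorem}

A function $u:X\to[0,\infty]$ is a \emph{Margulis function} if it is continuous and $\EE_x u(x_n)\leq\theta'u(x)+C$ for some $n\geq 1$ and $\theta'<1$. Iterating this inequality bounds $\int u\,d\nu$, uniformly over the stationary measures $\nu$ carried by $\{u<\infty\}$. The same bound holds for Ces\`aro limits of the laws of a walk started in $\{u<\infty\}$.

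\begin{corollary}\label{cor:finite}
Let $u$ be a Margulis function for an expanding walk. If no rational curve in $Z$ passes through a point of $\{u<\infty\}$, then $X_+\cap\{u<\infty\}$ is finite.
\end{corollary}

For $x\neq x'$, let $d_n=d(g_nx,g_nx')$, and let $\sigma$ be the first time at which $d_n>\delta_0$. Iterating Definition~\ref{def:expanding} gives
\begin{equation}\label{eq:escape}
\EE_x\big[d_n^{-\varepsilon};\,n<\sigma\big]\leq Ce^{-cn}d_0^{-\varepsilon}.
\end{equation}
Applying this from the first visit of $d_n$ to $(r/2,r]$, we get, uniformly in $r$,
\begin{equation}\label{eq:green}
\EE_x\,\#\{n<\sigma: r/2<d_n\leq r\}\leq C.
\end{equation}

The walk is reversible with respect to $\pi(x)=a(x)\sum_sa(sx)$, since $\pi(x)p(x,s)=a(x)a(sx)$. A stationary measure is carried by $X_+$. It integrates $\log\pi$, because $a\log a$ is bounded. If an ergodic one has an atom, then it is proportional to $\pi$ on one communicating class. This class has finitely many points with $a=1$, and all its points are adjacent to those, so it is finite. \emph{Until the end of Section~\ref{subsec:drift} we therefore assume that $\nu$ is ergodic and nonatomic.}

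\subsection{Entropy}

Consider the stationary process $(x_n,s_n)_{n\in\ZZ}$. Set $h_+=H(s_0\mid x_0)$ and $h_-=H(s_{-1}\mid x_0)$. For a finite Borel partition $\mathcal Q$ of $X$, let $h(\mathcal Q)$ be the entropy rate of the process $\alpha_n=(\mathcal Q(x_n),s_n)$.

\begin{lemma}\label{lem:entropy}
If the atoms of $\mathcal Q$ have diameter $\leq\delta_0$, then $h(\mathcal Q)>h_-$.
\end{lemma}

\begin{proof}
We have $H(\alpha_0,\dots,\alpha_{n-1})=nh_++i_n$, where $i_n\geq0$ is the mutual information between $x_0$ and $(\alpha_0,\dots,\alpha_{n-1})$. By reversibility and Jensen's inequality,
\[h_+=-\EE\log p(x_1,s_0^{-1})\geq h_-.\]
So we may assume equality. Then the law of $s_0^{-1}$ given $x_1$ is $p(x_1,\cdot)$. This means that the measure $m=\nu/\pi$ is invariant under the steps within $X_+$. It is finite, since $X_+$ is covered by the $S$-translates of $\{a=1\}$.

Let $b(x,x')=\min(a(x),a(x'))$ if $d(x,x')\leq\delta_0$, and $b(x,x')=0$ otherwise. Consider the walk on pairs defined by the weight $b$ and the diagonal action. It preserves the finite measure $b\,(\sum_sb\circ s)\,m\otimes m$, which does not charge the diagonal. Near the diagonal, this measure dominates a multiple of $\nu\otimes\nu$, and the transition probabilities are $p(x,s)+O(d(x,x'))$. Thus $d^{-\varepsilon}$ satisfies the Margulis inequality for this walk, and $\int d^{-\varepsilon}\,d(\nu\otimes\nu)<\infty$.

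By \eqref{eq:escape}, an independent point $x'$ of law $\nu$ satisfies $g_jx'\in\mathcal Q(x_j)$ for all $j<n$ with probability at most $Ce^{-cn}$. The point $x_0$ does so with probability one. Hence $i_n\geq cn-C$.
\end{proof}

\subsection{Flags and stable pairs}

Let $\VV=\bigoplus_\chi\VV^\chi$ be the Oseledets splitting of $(g_n)$. The line $x_0$ has equal forward and backward exponents, so it lies in one summand $\VV^{\chi_0}$. The subspaces $\VV^{>\chi}$ depend only on the past steps, and the subspaces $\VV^{\leq\chi}$ only on the future steps. Set $U=\VV^{>\chi_0}$.

We add to the state a full flag $F=(F_j)$ of $U$ refining the $\VV^{>\chi}$. Formally, let $\cY$ be the compact space of triples $y=(x,F,(s_{-1},s_{-2},\dots))$, where $x\in\PP(\VV)$ and $F$ is a flag of subspaces of $\VV$ of dimensions $1,\dots,\dim U$. A step $s$ moves $x$ and $F$ and is prefixed to the past. Let $T:\cY\to\cY$ undo the last step. The walk lifts to $\cY$. The measures which project to the law of $(x_0,(s_j)_{j<0})$ and are carried by refining flags form a nonempty compact convex set, preserved by the Markov operator. So we may fix an ergodic stationary measure $\mu$ among them. Let $\omega=(y_n)_{n\in\ZZ}$ be the corresponding process.

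Let $\gr^\chi=\VV^{\leq\chi}/\VV^{<\chi}$. Let $z_0$ consist of the image of $x_0$ in $\gr^{\chi_0}$ and of the flags induced by $F$ in the spaces $\gr^\chi$, for $\chi>\chi_0$. The $\sigma$-algebras $\cS_n$ generated by $z_n$ and $(s_j)_{j\geq n}$ decrease with $n$. The next lemma is in the spirit of Ledrappier's invariance principle \cite{led}.

\begin{lemma}\label{lem:stable}
The line $x_0$ is not $\cS_0$-measurable.
\end{lemma}

\begin{proof}
Otherwise $H(\alpha_{-1}\mid\cS_0)\leq h_-$. Using orthogonal complements, view $z_0$ as a point of a fixed compact manifold. Fix $\kappa>0$. Let $\zeta_n$ record $z_0$ up to precision $e^{-\kappa n}$, so that $H(\zeta_n)\leq C\kappa n+C$. The chain rule gives
\[nh(\mathcal Q)\leq H(\alpha_{-n},\dots,\alpha_{-1}\mid(s_k)_{k\geq0})\leq H(\zeta_n)+\sum_{j=0}^{n-1}H\big(\alpha_{-j-1}\mid\zeta_n,(s_k)_{k\geq-j}\big).\]
The cocycle has a single exponent on each $\gr^\chi$, so it distorts $z$ subexponentially. Hence $\zeta_n$ and $(s_k)_{k\geq-j}$ determine $z_{-j}$ up to an error which tends to zero in probability, uniformly in $j<n$.

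Approximate the law of $\alpha_{-1}$ given $\cS_0$ by a positive continuous function of $z_0$ and of the future steps, and evaluate this function at the approximate value of $z_{-j}$. This bounds each term of the sum by $h_-+o(1)$, uniformly in $j$. Thus $h(\mathcal Q)\leq h_-+C\kappa$ for all $\kappa$, contrary to Lemma~\ref{lem:entropy}.
\end{proof}

Given $\cS_0$, fix a generator of the image of $x_0$ in $\gr^{\chi_0}$. Its lift to $x_0$ is a random vector in an affine space directed by $\VV^{<\chi_0}$. Let $\mathbf H\subset\VV^{<\chi_0}$ be the direction of the affine span of its conditional law. As $\cS_1\subset\cS_0$, the step $s_0$ maps $\mathbf H$ into the corresponding space at time $1$. By ergodicity it maps it onto that space. By Lemma~\ref{lem:stable}, $\mathbf H\neq0$. For small $c>0$, we define a norm on $\mathbf H$ by
\[\|b\|_\omega=\sum_{n\geq0}e^{cn}\,|g_nb|\big/\|g_n|_{x_0}\|.\]
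Transport the unit ball of this norm from time $-\ell$ to time $0$, and divide it by the expansion factor of $x_{-\ell}$. We get a ball $B_\ell\subset\mathbf H$, and
\begin{equation}\label{eq:nested}
B_{\ell+1}\subset e^{-c}B_\ell.
\end{equation}

\subsection{Bounded subspaces}

For $y\in\cY$ with $x\not\subset U$, let $N_y=\mathrm{Hom}(x,U)$. It is filtered by the spaces $N^i_y=\mathrm{Hom}(x,F_i)$. For $w\in N_y$, let $x+w$ be the graph of $w$. Let $y+w$ be the state with line $x+w$ and with the same flag and past as $y$. Projection along $U$ identifies $N_{y+w}$ with $N_y$, equivariantly.

For $w\in N^i_y$, let $|w|_i$ be its norm in the line $N_y^i/N_y^{i-1}$. A word $g$ multiplies this norm by $e^{\lambda_i(g,y)}$, where $\lambda_i$ is a Birkhoff sum of a bounded function with positive mean. If $T^ky=T^{k'}y'$, then undoing $k$ steps and performing $k'$ steps defines a \emph{transport} $N_y\to N_{y'}$.

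A measurable family $(m_y)$ of measures on $N_y^i\smallsetminus N_y^{i-1}$ is \emph{$i$-admissible} if, for $\mu$-almost all $y$, it is the transport of $m_{Ty}$ and gives finite mass to each annulus $\{1/K\leq|w|_i\leq K\}$. We use the same word for measures on pairs $(w,\tilde w)\in(N_y^i\smallsetminus N_y^{i-1})\times N_y$, the annuli being defined by $w$.

The \emph{span} of a family of measures on pairs is the smallest subspace of $N_y$ containing almost every $\tilde w$. Its dimension is almost everywhere constant, and a sum of two admissible families is admissible. So we may fix an $i$-admissible family $(m^i_y)$ on pairs whose span $E_i(y)$ contains any other span almost everywhere. Let $\cY_0$ be a conull set with $T\cY_0\subset\cY_0$ on which the almost sure statements above hold, and whose points have $T$-orbits dense in $\operatorname{supp}\mu$.

\begin{lemma}\label{lem:bounded}
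\begin{enumerate}
\item For any $R>0$, there are sets $\cY_1\subset\cY_0$ of measure arbitrarily close to one with the following property. The transports between points of $\cY_1$ which change $|\cdot|_i$ by a factor in $[e^{-R},e^R]$ are uniformly bounded on $E_i$.
\item Let $(m_y)$ be an $i$-admissible family on vectors. For almost all $y$ and $m_y$-almost all $w$, we have $w\in E_i(y)$, and $E_i(y+w)=E_i(y)$ provided $y+w\in\cY_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose small balls in $E_i(y)$ such that any selection of one vector per ball is a basis, with uniform bounds. We can do so in such a way that each ball has $m^i_y$-mass $\geq c$ over a fixed annulus. Next choose $C$ such that $\{|\tilde w|>C\}$ has mass $<c$ over this annulus enlarged by $e^R$. All these constants can be made uniform on a set of large measure. A transport as in the statement preserves the measures. So it sends some vector of each ball to a vector of norm $\leq C$.

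(2) For the first claim, push $m_y$ forward by $w\mapsto(w,w)$. For the second, restrict $m_y$ to the equivariant set of those $w$ with $T^n(y+w)\in\cY_0$ for large $n$. For such $w$, the measure $m^i_{y+w}$ is defined by transport. Restrict it to the pairs $(w_1,\tilde w)$ with $|w_1|_i/|w|_i\in[1/K,K]$, normalize the result if it is nonzero, and project to $\tilde w$. This gives an equivariant measure $q_{y,w}$ of mass at most one. The family $\int\delta_w\otimes q_{y,w}\,dm_y(w)$ is $i$-admissible, so its span lies in $E_i(y)$. Letting $K\to\infty$ gives $E_i(y+w)\subset E_i(y)$, and the dimensions agree.
\end{proof}

We shall find a symmetry of one of the closed equivariant sets
\[Z_i(y)=\{w\in E_i(y):x+w\in Z\}.\]

\subsection{Proof of Theorem~\ref{thm:drift}}\label{subsec:drift}

Let $L$ be a large integer. No constant below depends on $L$, and ``with high probability'' refers to $L\to\infty$. Fix $\delta_1>0$ so small that one step cannot take two points from distance $\leq\delta_1$ to distance $\geq\delta_0/2$.

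\smallskip\noindent
$\bullet$ \textbf{The configuration.}
Choose $\ell$ uniformly in $\{L+1,\dots,2L\}$. Let $\omega'$ be a copy of $\omega$, conditionally independent of it given $\cS_{-\ell}$. We mark its attributes with primes. It has the same steps as $\omega$ from time $-\ell$ on. Let $v$ be a unit vector in $x_0$, and write $x_0'=\RR(v+b)$ with $b\in\mathbf H$.

Run a new trajectory $(h_ny_0)_{n\geq0}$ of the walk, independent of everything else given $y_0$. Together with the past of $\omega$, it forms a process with the law of $\omega$. From now on, $d_n=d(h_nx_0,h_nx_0')$. Also run a new trajectory $(h'_ny'_0)$. Couple it with the first so that, as long as their steps have agreed, they disagree at step $n$ with probability at most $Cd_n$. For a small $\delta>0$, set
\[\rho(\ell,n)=\max_{b_1\in B_\ell}|h_nb_1|/|h_nv|,\qquad\tau=\min\{n:\rho(\ell,n)\geq\delta\}.\]
Then $\tau\geq cL$ and $\rho(\ell,\tau)\in[\delta,C\delta]$. Consider the following conditions.
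\begin{enumerate}[label=(E\arabic*)]
\item We have $b\in RB_\ell$. At time $-\ell$, the two lines are at distance $\geq1/R$, their generators with a common image in $\gr^{\chi_0}$ have equal norms up to a factor $R$, and the two norms on $\mathbf H$ agree up to a factor $R$.
\item We have $\tau\leq CL$ and $|h_\tau b|\geq\delta|h_\tau v|/R$.
\item The two new trajectories take the same first $\tau$ steps.
\end{enumerate}

Seen from time $-\ell$, the law of $(\omega,\omega')$ does not depend on $\ell$. Moreover the conditional law of $b$ spans $\mathbf H$. By compactness we get $R,c_0>0$ such that the following holds for any random seminorm on $\mathbf H$, independent of $\omega'$ given $(\omega,\ell)$. With probability $\geq3c_0$, condition (E1) holds and the seminorm of $b$ is at least $1/R$ times its maximum on $B_\ell$.

Under (E1) we have $d_n\leq CR\delta$ for $n\leq\tau$. We choose $\delta$ so that $CR\delta<\delta_1/2$. Then $\tau<\sigma$. Since $d_0\geq e^{-CL}$, estimate \eqref{eq:escape} shows that (E1) implies $\tau\leq CL$ with high probability. By \eqref{eq:green}, the probability that (E1) holds and (E3) fails is $O(R\delta)$. We fix $\delta$ so small that the event $\cE$ defined by (E1)--(E3) has probability $\geq2c_0$ for large $L$. We shall shrink $\cE$ several times, always keeping probability $\geq c_0$.

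\smallskip\noindent
$\bullet$ \textbf{Comparison of the two cocycles.}
Let $f_j$ generate $\bigwedge^jF_j$ at time $0$. It has the top exponent of $\bigwedge^j\VV$. Modulo vectors of smaller exponent, its line is determined by $z_0$. So we can choose the generator $f'_j$ such that $f'_j-f_j$ has smaller exponent. This has been true since time $-\ell$. With high probability, therefore,
\begin{equation}\label{eq:future}
|g_n(f_j'-f_j)|\leq e^{-cL}|g_nf_j|,\qquad|g_nb|\leq e^{-cL}|g_nv|\qquad\text{for all }n\geq0.
\end{equation}
Now apply Oseledets' theorem to the new trajectory. The vector $f_j$ has the top exponent for it too, and $U$ has a complement on which all exponents are $\leq\chi_0$. Using \eqref{eq:future} for $n=0$, and $\tau\leq CL$, we may assume that on $\cE$,
\begin{equation}\label{eq:fresh}
|h_\tau(f_j'-f_j)|\leq e^{-cL}|h_\tau f_j|,\qquad\dist(h_\tau b,h_\tau U)\leq e^{-cL}|h_\tau v|.
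\end{equation}
In particular, replacing $y_0$ by $y_0'$ changes $\lambda_i(g_n,y_0)$ and $\lambda_i(h_\tau,y_0)$ by a bounded amount. By (E1) we also have $\rho'(\ell,\tau)\in[c,C]$.

\smallskip\noindent
$\bullet$ \textbf{The four endpoints are typical.}
Let $p=h_\tau y_0$ and $p'=h_\tau y_0'$. By \eqref{eq:nested}, for each $n$ there are boundedly many $\ell$ with $\rho(\ell,n)\in[c,C]$. Each $h_ny_0$ has law $\mu$. Hence, for any Borel set $A\subset\cY$,
\begin{equation}\label{eq:typical}
\Prob(\cE,\ p\in A)\leq\frac CL\sum_{n\leq CL}\Prob(h_ny_0\in A)\leq C\mu(A).
\end{equation}
The same argument with $\rho'$ applies to $p'$. So we may assume that $p,p'$ lie in a set $\cY_2$ of states whose last $k$ steps contribute at least $ck-C$ to each $\lambda_i$, for all $k$.

For each $i$, let $t_i$ be the first $n\geq 0$ with $\lambda_i(g_n,y_0)\geq\lambda_i(h_\tau,y_0)$. We may assume that $t_i\leq CL$. Let $q_i=g_{t_i}y_0$ and $q_i'=g_{t_i}y_0'$. For a given $n$, there are boundedly many $k$ with $h_ky_0\in\cY_2$ and $|\lambda_i(h_k,y_0)-\lambda_i(g_n,y_0)|\leq C$. Each such $k$ allows boundedly many $\ell$. So \eqref{eq:typical} also holds for $q_i$. By the comparison of cocycles, the same count with primes gives it for $q_i'$.

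By Lusin's theorem, we may now assume that all these points lie in a compact set $\cY_1$ as in Lemma~\ref{lem:bounded}(1), on which the maps $E_i\cap N^j$ and $Z_i$ are continuous. (Closed sets carry the topology of local Hausdorff convergence.) The transports
\[A_i:E_i(q_i)\to E_i(p),\qquad A_i':E_i(q_i')\to E_i(p')\]
and their inverses are then bounded.

Take a weak limit, as $L\to\infty$, of the law of all these data on $\cE$. In the limit, \eqref{eq:future} gives $q_i'=q_i$. By \eqref{eq:fresh} and (E2), we have $p'=p+w$ with $w\in N_p$ nonzero. The lines of $T^kp$ and $T^kp'$ are at distance $<\delta_1$ for all $k\geq0$.

\smallskip\noindent
$\bullet$ \textbf{The drift is admissible.}
We claim that the limit law of $(p,w)$ is dominated by $\int m_y\,d\mu(y)$, where the restriction of $(m_y)$ to each $N^i\smallsetminus N^{i-1}$ is $i$-admissible.

Consider the sum over $n$ of the laws of $(h_ny_0,h_nx_0')$ on the events $\{n<\sigma\}$. By \eqref{eq:green}, these measures on $\cY\times Z$ have bounded mass on each set $\{d\geq r\}$. Let $\mathbf m$ be a vague limit on $\{d>0\}$. It dominates the limit law of $p$ and the line of $p'$. Since $d_0\to0$, the measure $\mathbf m$ agrees on $\{0<d<\delta_1\}$ with its image under one step of the walk.

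The same is true for the part $\int m^0_y\,d\mu(y)$ of $\mathbf m$ whose projection to $\cY$ is absolutely continuous with respect to $\mu$. Indeed, a step preserves absolute continuity because $\mu$ is stationary. It preserves singularity because $T$ preserves $\mu$. Thus $m^0_y$ is the transport of $m^0_{Ty}$ on $\{d<\delta_1\}$.

Let $D_y$ be the set of nonzero $w\in N_y$ such that the lines of $T^ky$ and $T^k(y+w)$ are at distance $<\delta_1$ for all $k\geq0$. The transports to $y$ of the measures $m^0_{T^ny}|_{D_{T^ny}}$ increase with $n$. Their limit $m_y$ is equivariant, and agrees with $m_y^0$ on $D_y$.

It remains to bound the mass of annuli. The measure $\int m_{y_0}\,d\Prob(\omega)$ on pairs $(\omega,w)$ is invariant under the shift. Almost every orbit lies in $D$ at all early times, and leaves $D$ by \eqref{eq:escape}. So it meets the set $\{w\in D_{y_0},\ s_0w\notin D_{y_1}\}$ exactly once. This set has finite measure, because $d\geq\delta_1/C$ on it. The orbit of a point $(\omega,w)$ of the annulus $\{1/K\leq|w|_i\leq K\}$ meets this annulus at most
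\[n(\omega)=\#\{n\in\ZZ:|\lambda_i(g_n,y_0)|\leq2\log K\}<\infty\]
times. Hence the part of the annulus where $n(\omega)\leq n_1$ has finite measure, for every $n_1$. The claim follows.

\smallskip\noindent
$\bullet$ \textbf{Conclusion.}
By Lemma~\ref{lem:bounded}(2), we can choose a limit configuration and an index $i$ such that $w\in E_i(p)=E_i(p')$. Then $Z_i(p')=Z_i(p)-w$. By continuity on $\cY_1$, we also have $Z_i(p)=A_iZ_i(q_i)$ and $Z_i(p')=A_i'Z_i(q_i)$. So the affine map
\[\phi=w+A_i'A_i^{-1}\]
preserves $Z_i(p)$.

Its linear part is unipotent. Indeed, the line $N^j/N^{j-1}$ is $x^*\otimes\bigwedge^jF_j\otimes(\bigwedge^{j-1}F_{j-1})^*$. The transport from $q_i$ to $p$ sends its generator built from $g_{t_i}(v,f_j,f_{j-1})$ to the one built from $h_\tau(v,f_j,f_{j-1})$. The primed transport does the same with $(v+b,f_j',f'_{j-1})$. By \eqref{eq:future} and \eqref{eq:fresh}, the ratios of primed to unprimed generators tend to one under our identifications. Hence $A_i'A_i^{-1}$ acts trivially on the graded pieces of the filtration $E_i\cap N^j$.

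Therefore $\psi(k)=\phi^k(0)$ is a nonconstant polynomial in $k$, with $\psi(0)=0$ and $\psi(\ZZ)\subset Z_i(p)$. Let $y\in\operatorname{supp}\mu$ be any state with $x\not\subset U$, and choose $n_j\to\infty$ with $T^{n_j}p\to y$. The coefficients of the transported polynomials $\psi_j$ tend to zero. Choose $k_j\to\infty$ such that $\max_{t\in[0,1]}|\psi_j(k_jt)|=1$. A limit of the polynomials $\psi_j(k_jt)$ is a nonconstant polynomial $\psi_\infty:\RR\to N_y$ vanishing at $0$. As $Z$ is closed and invariant, it contains the rational curve $x+\psi_\infty$.\qed

\subsection{Proof of Corollary~\ref{cor:finite}}

Let $O\subset X_+$ be a finite communicating class. The function $u_O=\dist(\cdot,SO)^{-\varepsilon}$ is finite on $X_+\smallsetminus O$. We check that it is a Margulis function. Suppose a trajectory of length $n_0$ ends at a small distance $r$ from a point of $SO$, and pull this point back along the trajectory. If $a$ vanishes at one of the resulting points at a positive time, then the trajectory has probability $O(r)$, and its contribution is bounded. Otherwise the pulled-back trajectory starts in $SO$, and Definition~\ref{def:expanding} applies.

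So $\int u_O\,d\nu\leq C_O$ whenever $\nu$ is stationary with $\nu(O)=0$, or is a Ces\`aro limit from a point of $X_+\smallsetminus O$. In particular, no point of $O$ is a limit of points of other finite classes whose stationary masses are bounded below. Hence there are only countably many finite classes.

By Theorem~\ref{thm:drift}, every stationary measure with $\int u\,d\nu<\infty$ therefore charges a finite class. Apply this to a Ces\`aro limit from a point $x\in X_+\cap\{u<\infty\}$. The bound on $u_O$ shows that $x$ belongs to the class that is charged. If infinitely many classes arose in this way, a limit of their stationary measures would integrate $u$ and every $u_O$. This is impossible.\qed

\section{Random walks along sections of the limit set}\label{sec:walks}

We return to the setting of the introduction. Grassmannians are embedded in projective spaces by the Pl\"ucker map.

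\subsection{A criterion for expansion}

Let $Z$ be a closed $\Gamma$-invariant set of subspaces of $\cP_D$ of a fixed codimension $\geq3$. For a compact set $K\subset Z$ and $I\in Z$, let $\Lambda_K(I)$ be the set of accumulation points in $\Lambda$ of $\{\gamma:\gamma^{-1}I\in K\}$. We write the positions of a walk started at $I$ as $\gamma_n^{-1}I$, so that $(\gamma_n)$ is a path in $\Gamma$.

\begin{proposition}\label{prop:walk}
Suppose that, for all $I$ in a neighborhood of $K$ in $Z$, the polynomials of $I$ vanish on $\Lambda_K(I)$, and
\[\max_{\Lambda_K(I)}|f|\geq c\,\dist(f,I)\quad\text{for all }f\in\cP_D.\]
Let $a$ be equal to one near $K$, with $Z\cap\operatorname{supp}a$ inside this neighborhood. If $S$ is a large enough ball of $\Gamma$, then the walk is defined and expanding.
\end{proposition}

\begin{proof}
$\bullet$ \textbf{Branching.} Since $I$ has codimension $\geq3$, the set $\Lambda_K(I)$ contains three uniformly separated points. Fix a large $k_0$. Call $\gamma\in S$ an \emph{exit} from $I$ if $|\gamma|\geq k_0$ and $a(\gamma^{-1}I)=1$. By compactness, if $S$ is large, every $I\in X$ has exits very close to three uniformly separated points of $\Lambda$. For each unit $f\perp I$, it also has an exit very close to a point where $|f|\geq c/2$.

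The Gromov products of the three exits are bounded independently of $k_0$. Whatever the direction from which a vertex was reached, two of its exits lead away from that direction. By hyperbolicity, for large $k_0$, successive exits of this kind form an embedded binary tree of uniform quasigeodesics.

\smallskip\noindent
$\bullet$ \textbf{Convergence.} Fix $I$, and consider the subgraph of the Cayley graph of $(\Gamma,S)$ spanned by the $\gamma$ with $a(\gamma^{-1}I)=1$. Starting in a direction away from the identity, each vertex has $2^j$ descendants of generation $j$. Each vertex is such a descendant of at most $Cj$ vertices, because these lie near the geodesic joining it to the identity. Taking $j$ large, we see that the subgraph has Cheeger constant $\geq c$.

Every other vertex of the walk is joined to this subgraph by an edge whose weight is comparable to its own weight $\pi$. So the Markov operator has norm $\leq1-c$ on $\ell^2(\pi)$; see \cite[\S\,10]{woe}. The law of $\gamma_1$ is bounded by $\pi$. Hence $\Prob(\gamma_n=\gamma)\leq Ce^{-cn}$, uniformly in $\gamma$ and in the starting point. As $\Gamma$ has at most exponential growth,
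\begin{equation}\label{eq:speed}
\Prob(|\gamma_n|\leq cn)\leq Ce^{-cn}.
\end{equation}

Give $\Gamma\cup\Lambda$ a metric in which steps from $\gamma$ have length $\leq Ce^{-c|\gamma|}$. By \eqref{eq:speed}, the path $\gamma_n$ converges almost surely to a point $\eta\in\Lambda$, at a uniform rate in probability. The law $\nu_I$ of $\eta$ is therefore continuous in $I$. Combining \eqref{eq:speed} with $|\gamma_n|\geq|\gamma_0|-Cn$ also gives:
\begin{equation}\label{eq:shadow}
\text{the expected length of a path started at $\gamma$ tends to $0$ as $|\gamma|\to\infty$.}
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Nonconcentration.} Let $f\notin I$. With probability bounded below, the walk takes an exit adapted to $f$ and then follows the tree for a large fixed number of steps. By \eqref{eq:shadow},
\begin{equation}\label{eq:definite}
\nu_I(f\neq0)\geq c,
\end{equation}
with $c$ independent of $I$ and $f$. So the probability of $f(\eta)=0$, given the first $n$ steps, is always $\leq1-c$. By L\'evy's zero-one law, $\nu_I(f=0)=0$. By compactness and continuity,
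\begin{equation}\label{eq:noncon}
\nu_I(|f|<r)\to0\quad\text{as }r\to0,\text{ uniformly in $I\in X$ and unit $f\perp I$.}
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Expansion.} Suppose $\gamma^{-1}I\in X$. By Fact~\ref{fact:anosov}, one of three separated points of $\Lambda_K(\gamma^{-1}I)$ has a unit lift $v_\gamma$ with $|\gamma v_\gamma|\geq c\sigma_1(\gamma)$. The point $\eta_\gamma=[\gamma v_\gamma]$ is a zero of $I$. It is uniformly close to $\gamma$ in $\Gamma\cup\Lambda$ when $|\gamma|$ is large.

Let $\beta\in\mathrm{Hom}(I,\cP_D/I)$ be a unit tangent vector to the Grassmannian, and let $f\in I$ be a unit polynomial with $\|\beta f\|\geq c$. The element $\gamma$ maps the unit ball within distance $C\sigma_2$ of the line $\eta_\gamma$, on which $f$ vanishes. Hence $\|f\circ\gamma\|\leq C\sigma_1^{D-1}\sigma_2$. Evaluating at $v_\gamma$, we see that $(\beta f)\circ\gamma$ has norm at least $c\sigma_1^D|\beta f(\eta_\gamma)|$ modulo $\gamma^{-1}I$. Thus
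\[\|\gamma^{-1}\beta\|\geq c\,(\sigma_1/\sigma_2)(\gamma)\,|\beta f(\eta_\gamma)|.\]
By Fact~\ref{fact:anosov}, \eqref{eq:speed} and \eqref{eq:noncon}, we have $\log\|\gamma_n^{-1}\beta\|\geq cn$ with probability tending uniformly to one. Its absolute value is always at most $Cn$. So its expectation is $\geq1$ for some $n=n_0$. Taylor expansion gives Definition~\ref{def:expanding} for small $\varepsilon$ and $\delta_0$.
\end{proof}

\subsection{Repulsion from periodic spheres}\label{subsec:repulsion}

From now on we fix a closed $\Gamma$-invariant set $\cX$ of circles. A compact set $\Sigma\subset\Lambda$ is \emph{swept from $\xi\in\Sigma$} if every other point of $\Sigma$ lies with $\xi$ on a circle of $\cX$ contained in $\Sigma$. It is \emph{swept} if this holds for some $\xi$.

We also fix a finite union $\cL$, possibly empty, of $\Gamma$-orbits of periodic standard spheres. A standard sphere is \emph{free} if it is not contained in a sphere of $\cL$. By Lemma~\ref{lem:standard}(2) and Baire's theorem, a dense set of its points then lies on no sphere of $\cL$.

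Consider the swept standard spheres of a given type. Parametrize them by $I_D(\Sigma)$, where $D=1$ for linear spheres, and $D$ is the degree of $Y$ for Hermitian ones. Let $Z$ be the closure of the set of parameters. By Lemmas~\ref{lem:persist} and~\ref{lem:standard}, the parametrization is a homeomorphism onto an open subset of $Z$.

Let $K$ correspond to the spheres of diameter $\geq r_0$. By Section~\ref{subsec:dynamics}, we have $\Lambda_K(I_D(\Sigma))=\Sigma$. So Proposition~\ref{prop:walk} gives an expanding walk on spheres of diameter $\geq r_0/2$, which we call the \emph{standard walk}. For large $S$, it can follow any geodesic ray towards $\Sigma$. By \eqref{eq:shadow}, its hitting measure $\nu_\Sigma$ has full support in $\Sigma$.

\begin{lemma}\label{lem:repel}
The standard walk has a Margulis function which is finite exactly on the free spheres.
\end{lemma}

\begin{proof}
Let $\exc(\Sigma,\Sigma')=\max_{\eta\in\Sigma}\dist(\eta,\Sigma')$. Set $u(\Sigma)=\sum\exc(\Sigma,\Sigma')^{-\varepsilon'}$, where the sum runs over the finitely many $\Sigma'\in\cL$ of diameter $\geq r_0/4$. As above, $u$ is a Margulis function for small $\varepsilon'$ once we find $n$ such that
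\begin{equation}\label{eq:excess}
\EE\log\frac{\exc(\gamma_n^{-1}\Sigma,\gamma_n^{-1}\Sigma')}{\exc(\Sigma,\Sigma')}\geq1
\end{equation}
whenever $\exc(\Sigma,\Sigma')$ is positive and small enough.

Consider a sequence $\Sigma_k\to\Sigma\subset\Sigma'$ with $e_k=\exc(\Sigma_k,\Sigma')>0$. We claim that, after extraction, there is a polynomial $f$ with $c\leq\max_\Sigma|f|\leq C$ such that
\[\liminf_k\,\dist(\eta_k,\Sigma')/e_k\geq|f(\eta)|\quad\text{whenever }\eta_k\in\Sigma_k\text{ tends to }\eta.\]
Moreover, either $f$ is linear, or it is quadratic and $\Sigma$ is Hermitian or an ellipsoid.

Let $J$ be the space of linear forms vanishing on $\Sigma'$ if $\Sigma'$ is linear, and the space of such quadrics otherwise. On $\partial\Omega$, the distance to $\Sigma'$ is comparable to the maximum of $|f|$ over unit $f\in J$. If $\Sigma'$ is linear or the $\Sigma_k$ are Hermitian, take a unit $f_k\in J$ maximizing $\max_{\Sigma_k}|f_k|$. Then $f_k/e_k$ is bounded modulo the polynomials vanishing on $\Sigma_k$, and a multiple of its limit proves the claim.

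In the remaining case, $\Sigma_k=\partial\Omega\cap\PP(W_k)$, and $\Sigma$ is an ellipsoid cut out in its span by some $q\in J$. Let $e_k'$ be the largest distance from $f|_{W_k}$ to $\RR q|_{W_k}$, for unit $f\in J$. The ellipsoid $\{q=0\}$ of $\PP(W_k)$ lies within $Ce_k'$ of $\Sigma'\subset\partial\Omega$. By convexity of $\Omega$, it is within Hausdorff distance $Ce'_k$ of $\Sigma_k$. Hence $e_k\leq Ce_k'$. Take bounded $f_k\in J$ whose restriction to $W_k$ is orthogonal to $q$ and has norm $e_k'$. A multiple of the limit of $f_k|_{W_k}/e_k'$ proves the claim.

Estimate \eqref{eq:noncon} holds for these pairs $(\Sigma,f)$. Indeed, \eqref{eq:definite} follows for them from full support, continuity and compactness, and the rest of its proof is unchanged.

Finally, $\gamma$ is $C(\sigma_2/\sigma_1)$-Lipschitz on a neighborhood of $[v_\gamma]$ of fixed size. So for fixed $n$, the lower limit as $k\to\infty$ of the ratio in \eqref{eq:excess} for $\Sigma_k$ is at least $c(\sigma_1/\sigma_2)(\gamma_n)|f(\eta_{\gamma_n})|$. We conclude as in Proposition~\ref{prop:walk}.
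\end{proof}

\begin{corollary}\label{cor:return}
There is a compact set $\cX_0\subset\cX$ of free circles such that, for every free circle $Q\in\cX$, the set $\{\gamma:\gamma^{-1}Q\in\cX_0\}$ accumulates at every point of $Q$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:repel} to circles, and take a large sublevel set of the Margulis function. The walk visits it infinitely often almost surely, and the hitting measure has full support.
\end{proof}

\section{Families of swept sets}\label{sec:families}

We keep $\cX$ and $\cL$ fixed. If $\Sigma$ is swept from $\xi$, a point of $\Sigma\smallsetminus\{\xi\}$ is \emph{free} if it lies on no sphere of $\cL$.

\begin{definition}
Let $d\geq1$. A \emph{$d$-family} is a closed $\Gamma$-invariant set of pairs $(\xi,\Sigma)$, at least one of which has a free point, such that for all its members:
\begin{enumerate}[label=(F\arabic*)]
\item $\Sigma$ is swept from $\xi$;
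\item the lines joining $\xi$ to $\Sigma$ lie in a variety of dimension $\leq d+1$;
\item every neighborhood in $\Sigma$ of a free point contains a $d$-dimensional manifold.
\end{enumerate}
\end{definition}

We use the Hausdorff topology, and allow $\Sigma=\{\xi\}$. The goal of this section is the following.

\begin{proposition}\label{prop:produce}
If a $d$-family exists, then there is a free swept standard sphere of dimension $\geq d$.
\end{proposition}

We shall often use that free points persist:
\begin{equation}\label{eq:open}
\parbox{0.85\textwidth}{if $(\xi_n,\Sigma_n)\to(\xi,\Sigma)$ in a family, and $\eta_n\in\Sigma_n$ tends to a free point $\eta$, then for large $n$ the point $\eta_n$ is a limit of free points of $\Sigma_n$.}
\end{equation}
Indeed, the circles joining $\xi_n$ to $\eta_n$ have diameter $\geq r>0$. The finitely many spheres of $\cL$ of diameter $\geq r$ miss a neighborhood of $\eta$. So these circles are eventually free.

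\subsection{Regular families}

Let $\cK$ be an irreducible variety of dimension $d$ or $d+1$. In the first case, its \emph{regular points} are its smooth real points. In the second, they are the smooth points at which it meets $\partial\Omega$ transversally.

\begin{definition}
A \emph{regular $d$-family} is a closed $\Gamma$-invariant set $\cT$ of triples $(I,\xi,\Sigma)$, where the pairs $(\xi,\Sigma)$ form a $d$-family and $I\subset\cP_D$ is a subspace of fixed dimension vanishing on $\Sigma$. The parameter $I$ is called \emph{free} if some triple over it has a free point. We require that, for a fixed $k\in\{d,d+1\}$ and all triples with $I$ free:
\begin{enumerate}[label=(R\arabic*)]
\item $I=I_D(\cK_I)$, where $\cK_I$ is irreducible, of dimension $k$ and degree $\leq D$;
\item $\Sigma$ contains all regular points of $\cK_I$;
\item no $f\in\cP_D\smallsetminus I$ vanishes at all the free regular points in a neighborhood of a free point of $\Sigma$.
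\end{enumerate}
\end{definition}

For instance, suppose there is a free swept standard sphere of a given type. Then the closure of the set of swept spheres of this type, parametrized as in Section~\ref{subsec:repulsion}, is a regular family.

By (R2) and (R3), every triple over a free parameter has free points. By \eqref{eq:open}, the free parameters form an open subset of the set $Z$ of all parameters.

\begin{lemma}\label{lem:regularize}
If a $d$-family exists, then a regular one exists. It can be chosen so that, for $I$ free, the free points of $\Sigma$ are Zariski-dense in $\cK_I$, and $\cK_I$ is a cone with vertex $\xi$ if $k=d+1$.
\end{lemma}

\begin{proof}
Call a nonempty open subset $N$ of $\Sigma\smallsetminus\{\xi\}$ a \emph{patch} if its free points are dense, its Zariski closure $\cK$ is irreducible and smooth along $N$, and one of the following holds:
\begin{itemize}
\item $\dim\cK=d$, and $N$ is open in $\cK(\RR)$;
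\item $\dim\cK=d+1$, the variety $\cK$ is a cone with vertex $\xi$, and $N$ is open in $\cK\cap\partial\Omega$.
\end{itemize}
The points of a patch are regular, because a line joining two points of $\partial\Omega$ is transverse to $\partial\Omega$.

There are patches arbitrarily close to any free point. To see this, let $\mathcal C$ be the Zariski closure of the cone in (F2). Projection from $\xi$ identifies $\mathcal C\cap\partial\Omega\smallsetminus\{\xi\}$ with a real affine algebraic set of dimension $\leq d$. So the manifold given by (F3) has an open part which is open in $\mathcal C\cap\partial\Omega$. By Noetherianity, we can shrink it until all its nonempty open subsets have the same Zariski closure $\cK$. We then remove the singular points of $\cK$. If $\dim\cK=d+1$, then $\cK$ is a component of $\mathcal C$, hence a cone. Free points are dense by \eqref{eq:open}.

Given a patch $N\subset\Sigma_0$, fix a compact neighborhood in $N$ of a free point. The \emph{tangents} of $N$ are the limits of $\gamma_n^{-1}(\xi_0,\Sigma_0)$, where $\gamma_n$ tends to a point of this neighborhood. They form a $d$-family contained in the given one. Indeed, Corollary~\ref{cor:return} provides a tangent containing a free circle. By Fact~\ref{fact:anosov}, a tangent is also the limit of the sets $\gamma_n^{-1}N$.

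First choose a patch whose Zariski closure has the smallest possible dimension $k$, and let $D$ be its degree. Replace the family by the tangents of this patch. The Zariski closure of any patch is now a component of a limit of varieties of dimension $k$ and degree $D$. So it has dimension $k$ and degree $\leq D$.

Next choose a patch $N\subset\Sigma_0$, with Zariski closure $\cK$, such that $\dim I_D(\cK)$ is maximal. Let $\cT$ consist of the limits $(I,\xi,\Sigma)$ of $\gamma_n^{-1}(I_D(\cK),\xi_0,\Sigma_0)$ along the sequences defining the tangents of $N$. If $\cK'$ is the Zariski closure of a patch of $\Sigma$, then $I\subset I_D(\cK')$. Equality holds by maximality. This gives (R1), (R3) and the additional properties.

For (R2), let $\eta'\notin\xi^*$ be a regular point of $\cK_I$. By Lemma~\ref{lem:persist}, it is a limit of real points $\eta_n$ of $\gamma_n^{-1}\cK$. If $k=d+1$, transversality lets us take them in $\partial\Omega$. By Fact~\ref{fact:anosov}, the points $\gamma_n\eta_n$ tend to $\lim\gamma_n\in N$. So they eventually lie in $N$, and $\eta'\in\Sigma$. Such points $\eta'$ are dense among the regular points.
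\end{proof}

\subsection{A rational curve increases the dimension}

\begin{lemma}\label{lem:enlarge}
Let $\cT$ be a regular $d$-family. If a rational curve in $Z$ passes through a free parameter, then a $(d+1)$-family exists.
\end{lemma}

\begin{proof}
We begin with a local construction. Let $(I_t)$ be an immersed analytic arc of free parameters, and write $\cK_t=\cK_{I_t}$. Some smooth section $f_t\in I_t$ has derivative $\dot f_0\notin I_0$. By (R3), near any free point over $I_0$ there is a free regular point $\eta_0$ with $\dot f_0(\eta_0)\neq0$.

By Lemma~\ref{lem:persist}, the set $\{(t,x):x\in\cK_t(\RR)\}$ is a manifold near $(0,\eta_0)$. Its projection to $\PP(V)$ is an immersion there, because $\dot f_0(\eta_0)\neq0$. So for $t$ in a small interval $J$, the parts of the $\cK_t$ in a neighborhood $\mathcal U$ of $\eta_0$ foliate a $(k+1)$-manifold $\mathcal N$. By (R2), the set $N=\mathcal N\cap\partial\Omega$ is a $(d+1)$-manifold. It is contained in $\bigcup_t\Sigma_t$, for any choice of triples $(I_t,\xi_t,\Sigma_t)$.

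Apply this to an arc of the given rational curve. By Baire's theorem, on some subarc the points $\xi_t$ can be chosen in one closed ball of any prescribed radius. We may therefore assume that they all lie outside $\mathcal U$.

Let $\cT'$ be the set of limits $(\xi,\Sigma)$ of $(\gamma_n^{-1},\gamma_n^{-1}\overline N)$, where $\gamma_n$ tends to a point $\eta$ of a fixed compact neighborhood of $\eta_0$ in $N$. It is closed and invariant. The sets $\gamma_n^{-1}(\Lambda\smallsetminus\mathcal U)$ shrink to $\xi$, and $\Sigma_t\cap\mathcal U\subset N$. Hence:
\begin{equation}\label{eq:sub}
\parbox{0.85\textwidth}{for any $t_n\in J$, every limit of $\gamma_n^{-1}(I_{t_n},\xi_{t_n},\Sigma_{t_n})$ is a triple $(I',\xi,\Sigma')\in\cT$ with $\Sigma'\subset\Sigma$.}
\end{equation}
Each point of $\Sigma\smallsetminus\{\xi\}$ lies in such a set $\Sigma'$. This gives (F1). Applying Corollary~\ref{cor:return} to the circle joining $\xi_0$ to $\eta_0$ gives a member of $\cT'$ with a free point.

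Let us check (F2). The manifold $\mathcal N$ lies in a variety of dimension $k+1$, and so does any limit of the $\gamma_n^{-1}\mathcal N$. This suffices if $k=d$. If $k=d+1$, foliate $\mathcal N$ near $\eta$ by curves transverse to $\partial\Omega$. Their tangent lines near $\eta$ meet a fixed compact set disjoint from $\eta^*$, and $\gamma_n^{-1}$ contracts this set to $\xi$. So near a point $\eta'\in\Sigma\smallsetminus\{\xi\}$, the images of these curves converge to segments of lines through $\xi$. Thus the limit variety, which has dimension $d+2$, contains the line joining $\xi$ to $\eta'$.

Let us check (F3). Let $\eta'$ be a free point of $\Sigma$. Choose $t_n$ and $(I',\xi,\Sigma')$ as in \eqref{eq:sub} with $\eta'\in\Sigma'$. Then $I'$ is free. Fix $t\in J$ with $\eta\notin\cK_t$. The sets $\gamma_n^{-1}\Sigma_t$ shrink to $\xi$, so $\gamma_n^{-1}I_t$ has no free accumulation point. Hence the translated arcs between $t_n$ and $t$ start near $I'$ and leave a fixed compact neighborhood of $I'$ made of free parameters.

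Stop these arcs at their first exit. They lie on rational curves of a fixed degree, so they subconverge to a nontrivial continuum through $I'$ in a real algebraic curve. This continuum contains immersed analytic arcs arbitrarily close to $I'$. By \eqref{eq:sub}, each of their points carries a triple whose swept set lies in $\Sigma$. By (R2), (R3) and \eqref{eq:open}, these sets have free points close to $\eta'$. The local construction now yields a $(d+1)$-manifold in $\Sigma$, as close to $\eta'$ as we wish.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:produce}}

We may assume that $d$ is the largest integer for which a $d$-family exists. Take a regular family as in Lemma~\ref{lem:regularize}. Let $K$ be the set of parameters carrying a triple whose swept set contains a circle of $\cX_0$. It is a compact set of free parameters.

Let $I$ be free. The set $\Lambda_K(I)$ consists of zeros of $I$, by Fact~\ref{fact:anosov}. It contains all free points over $I$, by (F1) and Corollary~\ref{cor:return}. By (R3), \eqref{eq:open} and compactness, the hypothesis of Proposition~\ref{prop:walk} holds on a compact neighborhood of $K$ made of free parameters. By Lemma~\ref{lem:enlarge}, no rational curve of $Z$ meets this neighborhood. Corollary~\ref{cor:finite}, with $u=0$, shows that $K$ is finite.

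Fix a triple $(I,\xi,\Sigma)$ with $I$ free. Write $\cK=\cK_I$, and let $\Delta$ be the stabilizer of $I$ in $\Gamma$. The set $\{\gamma:\gamma^{-1}I\in K\}$ is a finite union of cosets of $\Delta$. So the limit set $\Lambda_\Delta=\Lambda_K(I)$ contains the free points of $\Sigma$, and is Zariski-dense in $\cK$. It remains to show that $\Sigma$ is a standard sphere.

\smallskip\noindent
$\bullet$ \textbf{The case $k=d+1$.} The vertices of the cone $\cK$ form a $\Delta$-invariant projective subspace containing $\xi$. This subspace contains $\Lambda_\Delta$, hence equals $\cK$. By (R2), the set $\Sigma=\cK\cap\partial\Omega$ is a linear sphere.

\smallskip\noindent
$\bullet$ \textbf{The case $k=d$.} Let $W$ be the span of $\cK$. After passing to a subgroup of finite index, the Zariski closure $G$ of $\Delta$ in $\PGL(W)$ is Zariski-connected. Let $W_0$ be the intersection of $W$ with the hyperplanes $\eta^*$, for $\eta\in\Lambda_\Delta$. By Fact~\ref{fact:anosov}, an invariant subspace not contained in $W_0$ contains $\Lambda_\Delta$, and so equals $W$.

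In particular $W/W_0$ is irreducible, and the unipotent radical of $G$ acts trivially on it. Suppose that a one-parameter subgroup of this radical moves a smooth real point of $\cK$. By (R2), its orbit lies in $\Sigma$. It accumulates at a point of $\PP(W_0)$, which is impossible since $\PP(W_0)$ misses $\partial\Omega$. Hence $G$ is reductive, and $W_0=0$.

Thus $G$ acts irreducibly and contains proximal elements. Its highest weight orbit contains $\Lambda_\Delta$, so it equals $\cK$, and $\Sigma=\cK(\RR)$ by (R2). Let $\eta$ be the repelling point of an element of $\Delta$ of infinite order. For a suitable maximal split torus, $\eta^*\cap W$ is the sum of all weight spaces but the highest. This hyperplane meets $\Sigma$ only at $\eta$, so there are just two extremal weights. Therefore $G$ is simple of real rank one; compact factors are excluded by proximality.

The identity component of $G$ preserves the convex hull of $\Sigma$, so a maximal compact subgroup of it fixes a nonzero vector. By the Cartan--Helgason theorem \cite[Ch.\,V, Th.\,4.1]{hel}, the representation $W$ is the $j$-th Cartan power of $\RR^{m,1}$ or of $W_\KK$, for some $j\geq1$.

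Now $\Sigma$ contains a circle $Q$. It is a conic, since $\cK$ is cut out by quadrics. For $y\in Q$, the function $B(y,\cdot)^j$ is the restriction of a linear form on $W$, where $B$ denotes the invariant form in both cases. It is not identically zero on $Q$. As $B\geq0$, it vanishes to order $\geq2j$ at $y$. Hence $j=1$.

In the real case, $\Sigma$ is an ellipsoid in $\PP(W)$, hence a linear sphere. In the other cases, we must check the tangent hyperplanes. Each sphere of $\cL$ meets $\Sigma$ in a proper algebraic subset. So free points are dense, and $\Lambda_\Delta=\Sigma$. The equality $\eta^*\cap W=\eta^\perp$ holds at repelling points, hence everywhere by continuity. Thus $\Sigma$ is a Hermitian sphere.\qed

\section{Proofs of the main results and an example}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:families}}

We prove the following by descending induction on $d\geq1$. There is a finite union $\cL_d$ of orbits of periodic swept standard spheres, such that every swept standard sphere of dimension $\geq d$ is contained in a sphere of $\cL_d$. For $d>\dim\partial\Omega$, take $\cL_d=\emptyset$.

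Suppose that $\cL=\cL_{d+1}$ has been constructed. By Proposition~\ref{prop:produce}, there is no $(d+1)$-family relative to $\cL$. Consider one of the finitely many types of standard spheres of dimension $d$. By Lemma~\ref{lem:enlarge}, no rational curve of parameters passes through a free swept sphere of this type. By Lemma~\ref{lem:repel} and Corollary~\ref{cor:finite}, only finitely many free swept spheres of this type have diameter $\geq r_0$. So the free swept spheres of dimension $d$ are periodic and form finitely many orbits. Adding them to $\cL$ gives $\cL_d$.

The circles of $\cX$ are swept, so $\cL_1$ satisfies (1). For (2), let $\Sigma\in\cL_1$. The set of points from which $\Sigma$ is swept is nonempty, closed, and invariant under the stabilizer of $\Sigma$. This stabilizer acts minimally on its limit set $\Sigma$. So $\Sigma$ is swept from each of its points.\qed

\subsection{Proof of Theorem~\ref{thm:closure}}

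Let $\cX$ be the closure of the $\Gamma$-orbit of the set of circles in $\partial P$, and apply Theorem~\ref{thm:families}. By Baire's theorem, some translate $\Sigma$ of some $\Sigma_i$ contains a nonempty open set of circles of $\partial P$. By Lemma~\ref{lem:standard}(2), it contains $\partial P$.

As $\Sigma$ is periodic, the chords of its translates form a closed set of lines. Conversely, every chord of $\Sigma$ is a chord of a circle of $\cX$. It is therefore a limit of lines contained in translates of $P$.\qed

\subsection{Proof of the corollaries}

A Hermitian sphere spans a projective space of dimension at least $7$. This proves Corollary~\ref{cor:dimension} when $\dim M\leq6$.

Next, consider three points of $Y$ which do not lie on the boundary of a common $\KK$-line. A real linear combination of the corresponding matrices, with nonzero coefficients, has rank three. So every circle in $Y$ lies on the boundary of a $\KK$-line, and the same follows for every linear sphere in $Y$. Thus $\dim P\leq\dim_\RR\KK\leq8$ in case (2) of Theorem~\ref{thm:closure}. This completes the proof of Corollary~\ref{cor:dimension}.

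For Corollary~\ref{cor:dense}, apply Theorem~\ref{thm:families} to the closure of the set of circles of the given submanifolds. If their union is not dense, then by (2) no $\Sigma_i$ equals $\partial\Omega$. By the Baire argument above, each submanifold of the family lies in the one defined by some $\Sigma_i$. By maximality it is equal to it. So the family is finite.\qed

\subsection{A plane whose closure is not totally geodesic}

\begin{example}\label{ex:chain}
Let $\Gamma$ be a uniform lattice of $\mathrm{PU}(2,1)$, acting on $V=W_{\mathbb C}\simeq\RR^8$. It is projective Anosov and preserves the interior of the convex hull of $Y$. By \cite[Th.\,1.4]{dgk}, it acts strongly convex cocompactly on some domain $\Omega$, with $\Lambda=Y$.

The linear spheres are exactly the boundaries of the complex lines of $\mathbb H^2_{\mathbb C}$. There are uncountably many of them, and only countably many are periodic. Let $P$ be the flat disk bounded by a nonperiodic one. In Theorem~\ref{thm:closure} we must have $\Sigma=Y$. So the closure of $\Gamma\cdot P$ is the union of all chords of $Y$. This is a six-dimensional submanifold of the cubic hypersurface $\{\det=0\}$.
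\end{example}

\appendix
\section{Some open questions}\label{app}

Theorem~\ref{thm:closure} describes the lines which are limits of lines of $\Gamma\cdot P$. It says less about the limit planes themselves.

\begin{question}
What is the closure of $\Gamma\cdot P$ in the Grassmannian?
\end{question}

Our argument is topological in its conclusions, and does not classify stationary measures.

\begin{question}
Do the rays of $P$, chosen according to Lebesgue measure on $\partial P$, equidistribute in the closure of $P$?
\end{question}

\begin{question}
For which strongly convex cocompact groups does a similar theorem hold for all planes meeting the interior of the convex core, as in \cite{mmo,lo}?
\end{question}

\end{document}
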